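\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\def\C{{\mathbf{C}}}
\def\N{{\mathfrak{N}}}
\def\Re{\mathop{\mathrm{Re}}}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\begin{document}
\title{Deficiency of the logarithmic derivative of an entire function of small order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
A conjecture of W. Fuchs, that zero is not a deficient value of $f'/f$ for a transcendental entire function $f$ of order less than $1/2$, is disproved for every order $\rho\in(0,1/2)$. The largest possible deficiency lies between $\exp(-C/\rho^2)$ and $C\exp(-c/\rho^2)$.
\end{abstract}

Let $f$ be a transcendental entire function of order less than $1/2$, and $z_k$ its zeros, repeated according to multiplicity. There are infinitely many of them, and by Hadamard's theorem
\begin{equation}\label{F}
F(z)=\frac{f'(z)}{f(z)}=\sum_k\frac{1}{z-z_k}.
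\end{equation}
So $F$ is a transcendental meromorphic function. In the standard notation of Nevanlinna theory \cite{GO}, its {\em deficiency} at zero is
$$\delta(0,F)=\liminf_{r\to\infty}\frac{m(r,1/F)}{T(r,F)}.$$

W. Fuchs conjectured that $\delta(0,F)=0$ for all such $f$, see \cite{ELR,MR}. Eremenko, Langley and Rossi \cite{ELR} proved that $\delta(0,F)\leq 1-\cos\pi\rho$ for functions of order $\rho$, which settles the case $\rho=0$. Miles and Rossi \cite{MR} improved this estimate for $0<\rho<2^{-11}$. We know of no earlier example with $\delta(0,F)>0$.

We show that the conjecture fails for every $\rho\in(0,1/2)$. Moreover, if $d(\rho)$ is the supremum of $\delta(0,F)$ over all $f$ of order at most $\rho$, then
$$\log\frac{1}{d(\rho)}\asymp\frac{1}{\rho^2},\quad\rho\to 0.$$

The following normalization resembles the one used by Eremenko \cite{E} to extend Ostrowski's description of normal functions in $\C^*$. The mean
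$$\N(t)=\frac{1}{2\pi}\int_{-\pi}^{\pi}\log|f(e^{t+i\theta})|\,d\theta$$
is convex, and its right derivative at $t=\log r$ is $n(r)$, the number of zeros in $|z|\leq r$. One divides $f(rz)$ by the monomial which corresponds to the tangent line of $\N$:
\begin{equation}\label{norm}
f_r(z)=f(rz)e^{-\N(\log r)}z^{-n(r)},\qquad
rzF(rz)=n(r)+z\frac{f_r'(z)}{f_r(z)}.
\end{equation}
Think of the zeros as positive charges on the cylinder with coordinate $\log z$. The monomial produces a constant field $n(r)$. For suitable $r$, the slope of $\N$ grows only by $O(\rho n(r))$ on the next unit interval, and this is the charge available to cancel the field. So we have to find how much positive charge is needed to cancel a given field on a given set. It turns out that this is controlled by the analytic capacity of the set.

Everywhere below, $C$ and $c$ are positive absolute constants, not always the same.
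\vspace{.1in}

The {\em analytic capacity} $\gamma(K)$ of a compact set $K$ is the supremum of $|\lim_{w\to\infty}w\phi(w)|$ over all $\phi$ holomorphic outside $K$ with $|\phi|\leq 1$ and $\phi(\infty)=0$.

Take a closed unit square centered at $0$. Replace it by its four corner squares of side $1/4$, and repeat this with each new square. After $q\geq 1$ steps we have $4^q$ squares $Q_j$ of side $s=4^{-q}$, with centers $c_j$. The function $x+2y$ maps the four corner squares of $[0,1]^2$ onto the four quarters of $[0,3]$. So after a rotation we have
\begin{equation}\label{proj}
\bigcup_j\,[\Re c_j-Ls,\,\Re c_j+Ls]=[-L,L],\qquad L^2=9/20.
\end{equation}
Let $K$ be the union of the concentric squares $2Q_j$ of side $2s$. These are disjoint and lie in the open unit disc.

Mateu, Tolsa and Verdera \cite{MTV} proved that $\gamma(\bigcup Q_j)\leq Cq^{-1/2}$, and Tolsa \cite{T} proved that $\gamma(A\cup B)\leq C(\gamma(A)+\gamma(B))$ for compact sets. As $K$ is a union of four translates of $\bigcup Q_j$, we have
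\begin{equation}\label{cap}
\gamma(K)\leq Cq^{-1/2}.
\end{equation}

The first lemma is proved by a duality argument, of the kind which is familiar in the theory of analytic capacity.

\begin{lemma}\label{lemma1}
Let $h$ be holomorphic for $|w|\leq 2$, with $|h|\leq M$ there, and let $\eta>0$. Then there is a positive measure $\mu$ on $\partial K$, of mass at most $C(Mq^{-1/2}+\eta e^{Cq})$, such that for every $j$
\begin{equation}\label{shield}
h(w)+\int\frac{d\mu(t)}{w-t}+\eta\sum_{i\neq j}\frac{1}{w-c_i}=0
\quad\mbox{in the interior of }2Q_j.
\end{equation}
\end{lemma}

{\em Proof.} Let $X_j=\{w:|w-c_j|\leq s/2\}$ and $X=\bigcup X_j$. By analytic continuation, it is enough to obtain (\ref{shield}) on $X_j$. Define $\Phi\in C(X)$ by
$$\Phi(w)=-h(w)-\eta\sum_{i\neq j}\frac{1}{w-c_i},\quad w\in X_j.$$
Fix $m>0$. The functions $\int d\mu(t)/(w-t)$, where $\mu$ is a positive measure on $\partial K$ of mass at most $m$, form a compact convex subset of $C(X)$. Suppose that $\Phi$ is not in this subset. By the Hahn--Banach theorem there is a complex measure $\nu$ on $X$ such that
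\begin{equation}\label{sep}
\Re\int\Phi\,d\nu>mb,
\end{equation}
where
$$g(t)=\int\frac{d\nu(w)}{w-t},\qquad b=\max\{0,\,\max_{\partial K}\Re g\}.$$
The function $g$ is holomorphic outside $X$, and $g(\infty)=0$. By the maximum principle, $\Re g\leq b$ in the region $\Omega=\overline{\C}\backslash K$. We estimate the two parts of the integral in (\ref{sep}).

If $b=0$, then $g=0$ in $\Omega$. If $b>0$, put $\phi=g/(2b-g)$, so that $|\phi|\leq 1$ in $\Omega$ and $\phi(\infty)=0$. Let $|t|=2$. The function $(\phi(w)-\phi(t))/(w-t)$ is holomorphic in $\Omega$. Its modulus is at most $2$ for $|w|\leq 1$, and hence in all of $\Omega$. At infinity it has the form $-\phi(t)/w+O(w^{-2})$. Therefore $|\phi(t)|\leq 2\gamma(K)$. Also $|\phi(t)|\leq 1/2$ by the Schwarz lemma. As $g=2b\phi/(1+\phi)$, we obtain $|g(t)|\leq 8b\gamma(K)$, and this is true for $b=0$ as well. Now Cauchy's formula gives
\begin{equation}\label{part1}
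\left|\int h\,d\nu\right|=\frac{1}{2\pi}\left|\int_{|t|=2}h(t)g(t)\,dt\right|\leq 16Mb\gamma(K).
\end{equation}

For the second part we use the non-negative harmonic function $P=b-\Re g$ in $\Omega$, which has $P(\infty)=b$. For a square $Q$ obtained at step $l$, $0\leq l\leq q$, let $\Gamma(Q)$ be the circle of radius $1.7\cdot 4^{-l}$ about its center. The set $K$ is contained in the union of the doubled squares of step $l$. The circle $\Gamma(Q)$ surrounds $2Q$ and none of the others, and its distance from $K$ is at least $4^{-l-1}$. If $Q'$ is a corner square of $Q$, then $\Gamma(Q')$ is joined to $\Gamma(Q)$ by a segment of the extended diagonal of $Q$, whose distance from $K$ is at least $4^{-l-2}$. So Harnack's inequality gives $\max_{\Gamma(Q')}P\leq C\max_{\Gamma(Q)}P$. On the circle of step $0$ it gives $P\leq Cb$. Thus
$$-\Re g\leq P\leq be^{Cq}\quad\mbox{on every }\Gamma(Q_i).$$
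The average of $1/(w-t)$ over $t\in\Gamma(Q_i)$ equals $0$ for $w\in X_i$, and $1/(w-c_i)$ for $w\in X\backslash X_i$. It follows that
\begin{equation}\label{part2}
-\Re\int_{X\backslash X_i}\frac{d\nu(w)}{w-c_i}\leq be^{Cq}.
\end{equation}

Summing (\ref{part2}) over $i$ and using (\ref{part1}), we find
$$\Re\int\Phi\,d\nu\leq b\left(16M\gamma(K)+\eta 4^qe^{Cq}\right).$$
This contradicts (\ref{sep}) if we take for $m$ the number in parentheses. In view of (\ref{cap}), the lemma is proved.
\vspace{.1in}

Next we take a convex function of $\Re w$ whose slope grows slowly, and rearrange its Riesz mass so as to produce a logarithmic well at every $c_j$.

\begin{lemma}\label{lemma2}
Let $0<\sigma<1/100$. There exist $q\leq C\sigma^{-2}$, $\eta\geq\exp(-C\sigma^{-2})$, real numbers $b_j$, and a subharmonic function $v\leq C$ in the disc $|w|<10$, such that

\noindent
(i) $v(w)=e^{\sigma\Re w}$ for $9\leq|w|<10$, and

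\noindent
(ii) $v(w)=b_j+\eta\log(|w-c_j|/s)$ for $|w-c_j|<s$ and every $j$.
\end{lemma}

{\em Proof.} Put $V(w)=e^{\sigma\Re w}$. For $|w|<10$ we have $|V-1|\leq C\sigma$ and $\Delta V\geq\sigma^2/2$. Replacing $V$ in the disc $|w|<4$ by its Poisson integral $H$, we obtain a subharmonic function $V_1$. As $|H-1|\leq C\sigma$, the holomorphic function $h=2\partial H/\partial w$ satisfies $|h|\leq C\sigma$ for $|w|\leq 2$. Apply Lemma~\ref{lemma1} to this $h$, and put
$$U(w)=\int\log|w-t|\,d\mu(t)+\eta\sum_i\log|w-c_i|.$$
Equation (\ref{shield}) says that $H+U-\eta\log|w-c_j|$ is constant inside $2Q_j$.

The total mass $\kappa$ of the potential $U$ satisfies $\kappa\leq C_1(\sigma q^{-1/2}+\eta e^{C_1q})$ with an absolute constant $C_1$. We choose $\eta=e^{-C_1q}/q$, so that
$$\kappa\leq C_1(\sigma q^{-1/2}+q^{-1}).$$
Fix a smooth function $\chi$, $0\leq\chi\leq 1$, which equals $1$ for $|w|\leq 5$ and $0$ for $|w|\geq 9$. We define $v=V_1+\chi U$. This function is subharmonic for $|w|<5$, is bounded from above by $C(1+\kappa)$, and satisfies (i) and (ii).

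In the ring $4<|w|<10$, the function $U$ is harmonic and $|U|+|\nabla U|\leq C\kappa$. Hence $\Delta v\geq\sigma^2/2-C\kappa$ there. This is positive if $q$ is the integer part of $C_2\sigma^{-2}$, with a sufficiently large absolute constant $C_2$. This proves the lemma.
\vspace{.1in}

For the estimate in the opposite direction we return to (\ref{norm}). Let $\nu_r$ be the measure which gives mass $1/n(r)$ to each point $z_k/r$ with $r<|z_k|\leq 4r$.

\begin{lemma}\label{lemma3}
Let $f$ be of order at most $\rho$, where $\rho>0$ is less than some absolute constant. Then there are arbitrarily large $r$ such that
\begin{equation}\label{doubling}
T(8r,F)\leq 8T(r,F),
\end{equation}
the mass of $\nu_r$ is at most $C\rho$, and
\begin{equation}\label{field}
\left|\int\frac{d\nu_r(t)}{z-t}\right|\geq\frac18-\frac{r|F(rz)|}{n(r)}
\quad\mbox{for }1<|z|<2,\; f(rz)\neq 0.
\end{equation}
\end{lemma}

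{\em Proof.} The functions $n(t)$ and $T(t,F)$ are non-decreasing and of order at most $\rho$. So $n(t)T(t,F)t^{-3\rho}$ tends to $0$. Being upper semicontinuous, it attains its maximum on every ray $[r_0,\infty)$ with $r_0$ large, at some point $r$. As both factors are non-decreasing, we have
$$n(Rr)\leq R^{3\rho}n(r),\quad T(Rr,F)\leq R^{3\rho}T(r,F),\quad R\geq 1.$$
This gives (\ref{doubling}) and the bound for the mass.

By (\ref{F}), the second identity in (\ref{norm}) can be written as
$$rzF(rz)=n(r)+\sum_{|z_k|\leq r}\frac{z_k}{rz-z_k}
+n(r)z\int\frac{d\nu_r(t)}{z-t}+\sum_{|z_k|>4r}\frac{rz}{rz-z_k}.$$
Let $1<|z|<2$. Each of the $n(r)$ terms of the first sum has real part at least $-1/2$. The modulus of the last sum is at most
$$\sum_{|z_k|>4r}\frac{4r}{|z_k|}\leq 4n(r)\int_4^\infty\frac{R^{3\rho}-1}{R^2}\,dR\leq C\rho n(r)\leq\frac{n(r)}{4}.$$
Taking real parts, we obtain (\ref{field}).
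\vspace{.1in}

We can now state the result.

\begin{theorem}
There are absolute constants $C,c>0$ such that for every $\rho\in(0,1/2)$:

\noindent
a) there is an entire function $f$ of order $\rho$ with
$$\delta(0,f'/f)\geq\exp(-C/\rho^2);$$

\noindent
b) every transcendental entire function $f$ of order at most $\rho$ satisfies
$$\delta(0,f'/f)\leq C\exp(-c/\rho^2).$$
\end{theorem}

{\em Proof of a).} Put
$$a=\pi/200,\quad\sigma=a\rho,\quad\lambda=e^{a(1+20i)},$$
and let $q,s,\eta,v$ be as in Lemma~\ref{lemma2}. For integers $k\geq 0$ consider the regions
$$B_k=\{z=\lambda^ke^{aw}:|w|<10\}.$$
We use $w$ as a conformal coordinate in $B_k$. These regions are disjoint. Indeed, modulo $400i$, two of the points $k(1+20i)$ differ by at least $20$ either in real part or in imaginary part.

In $B_k$ we have $|z|^\rho=R_ke^{\sigma\Re w}$, where $R_k=e^{\sigma k}$. So by (i), the function
$$u(z)=R_kv(w)\;\mbox{ in }B_k,\qquad u(z)=|z|^\rho\;\mbox{ outside all }B_k$$
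is subharmonic in $\C$, and $u(z)\leq C|z|^\rho$. For $0<x\leq 1$, denote by $D_{k,j}(x)$ the part of $B_k$ where $|w-c_j|<xs$.

We pass from $u$ to an entire function by the usual $\bar\partial$-method; see \cite{EGP} for a similar use of it. H\"ormander's theorem \cite[Theorem 4.2.1]{H} says that if $u$ is subharmonic in $\C$ and $G$ is smooth, then the equation $\bar\partial\omega=\bar\partial G$ has a solution with
\begin{equation}\label{hor}
\int_\C\frac{|\omega|^2e^{-2u}}{(1+|z|^2)^2}\,dxdy\leq\int_\C|\bar\partial G|^2e^{-2u}\,dxdy,
\end{equation}
provided that the right hand side is finite.

Fix a smooth function $\psi$, $0\leq\psi\leq 1$, with compact support in the unit disc, and equal to $1$ in the concentric disc of radius $0.9$. We put
$$G(z)=A_{k,j}\,\psi\left(\frac{w-c_j}{s}\right)\;\mbox{ in }D_{k,j}(1),\qquad
A_{k,j}=\exp\left(R_k(b_j+\eta\log 0.9)-k\right),$$
and $G=0$ elsewhere. By (ii), we have $A_{k,j}e^{-u}\leq e^{-k}$ on the support of $\bar\partial G$ in $D_{k,j}(1)$. The Dirichlet integral is conformally invariant, so the right hand side of (\ref{hor}) is at most $C4^q\sum_ke^{-2k}<\infty$. Thus
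$$f=G-\omega$$
is an entire function. We have $|G(z)|\leq\exp(C|z|^\rho)$. From this, (\ref{hor}) and the mean value inequality for $|f|^2$ in discs of radius $1$, we obtain
\begin{equation}\label{growth}
\log|f(z)|\leq C|z|^\rho\quad\mbox{for large }|z|.
\end{equation}

In $D_{k,j}(0.8)$ we have $G=A_{k,j}$, so $\omega$ is holomorphic there. By (ii),
$$e^u\leq A_{k,j}e^k(8/9)^{\eta R_k}\quad\mbox{in }D_{k,j}(0.8).$$
So (\ref{hor}) and Cauchy's estimates give
$$|\omega|+|\omega'|\leq A_{k,j}e^{O(k)}(8/9)^{\eta R_k}\quad\mbox{in }D_{k,j}(0.7),$$
where the constant in $O(k)$ may depend on $\rho$. Since $R_k$ grows exponentially, $f=(1+o(1))A_{k,j}$ in $D_{k,j}(0.7)$ as $k\to\infty$. For fixed $j$ we have $|\log A_{k,j}|\to\infty$, so $f$ is not constant. As $\log(9/8)>1/10$, we also have
\begin{equation}\label{small}
|f'/f|\leq\exp(-\eta R_k/10)\quad\mbox{in }D_{k,j}(0.7)
\end{equation}
for all large $k$ and all $j$.

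Now let $r$ be large, and write $\log r=a(k+x)$ with an integer $k$ and $|x|\leq 1/2$. Then $r^\rho\leq 2R_k$. By (\ref{proj}) there is $j$ with $|x-\Re c_j|\leq Ls$. The line $\Re w=x$ meets the disc $|w-c_j|<0.7s$ in a segment of length at least $2s\sqrt{0.49-L^2}=0.4s$. So (\ref{small}) holds on an arc of the circle $|z|=r$ of angular measure $0.4as$, and
\begin{equation}\label{prox}
m(r,f/f')\geq cs\eta r^\rho\quad\mbox{for all large }r.
\end{equation}
On the other hand, Jensen's formula, the lemma on the logarithmic derivative and (\ref{growth}) give
$$T(r,f'/f)\leq N(r,1/f)+O(\log r)\leq Cr^\rho.$$
Therefore $\delta(0,f'/f)\geq cs\eta\geq\exp(-C/\rho^2)$. By (\ref{growth}), (\ref{prox}) and the First Main Theorem, the order of $f$ is exactly $\rho$. This proves a).
\vspace{.1in}

For b) we need one more lemma. It says that a positive deficiency keeps the zeros of $f$ away from some points where $F$ is small.

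\begin{lemma}\label{lemma4}
There is an absolute constant $\epsilon_0>0$ with the following property. Let $0<\epsilon\leq\epsilon_0$ and $\epsilon<\delta(0,F)$, and let $r$ be sufficiently large and satisfy (\ref{doubling}). Then there is a set $E$ in the ring $1<|z|<2$ such that $\{|z|:z\in E\}$ has length at least $1/2$, and for $z\in E$
$$|F(rz)|\leq e^{-\epsilon T(r,F)},\qquad |z-z_k/r|\geq\epsilon^2\quad\mbox{for all }k.$$
\end{lemma}

{\em Proof of the lemma.} Write $T=T(r,F)$ and $\tau=\epsilon^2$. Let $\alpha$ run over the zeros and $\beta$ over the poles of $F(rz)$ in $|z|<4$, with multiplicities. By (\ref{doubling}) their total number $p$ is at most $CT$. The Poisson--Jensen formula in $|z|<4$, together with (\ref{doubling}), gives
\begin{equation}\label{PJ}
\log|F(rz)|=H(z)+\sum_\alpha\log|z-\alpha|-\sum_\beta\log|z-\beta|,
\end{equation}
where $H$ is harmonic and $|\nabla H|\leq CT$ for $|z|\leq 3$.

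By Cartan's covering lemma \cite[Ch. I, \S7]{L}, there are discs with the sum of radii at most $1/4$ such that, for $z$ outside these discs, the $l$-th nearest of our $p$ points is at distance at least $l/(8p)$ from $z$. For such $z$,
\begin{equation}\label{cartan}
\sum_{t=\alpha,\beta}\log\left(1+\frac{2\tau}{|z-t|}\right)
\leq\sum_{l=1}^p\log\left(1+\frac{16\tau p}{l}\right)\leq CT\tau\log\frac1\tau.
\end{equation}
The circles about $0$ in the ring $1<|z|<2$ which miss these discs have radii filling a set of length at least $1/2$. As $m(t,1/F)\geq\epsilon T$ for $t\geq r$, each of them contains a point $z$ with $\log|F(rz)|\leq-\epsilon T$. Let $E$ be the set of these points.

Fix $z\in E$, and let $|\zeta-z|=x$, where $\tau<x<2\tau$. Then
$$\log\frac{|\zeta-\alpha|}{|z-\alpha|}\leq\log\left(1+\frac{2\tau}{|z-\alpha|}\right),\qquad
\log\frac{|z-\beta|}{|\zeta-\beta|}\leq\log^+\frac{|z-\beta|}{\bigl||z-\beta|-x\bigr|}.$$
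The average of the last expression over $x\in(\tau,2\tau)$ is at most $C$ when $|z-\beta|\leq 4\tau$, and at most $C\tau/|z-\beta|$ otherwise. In both cases it is at most $C\log(1+2\tau/|z-\beta|)$. So by (\ref{PJ}) and (\ref{cartan}) we can choose $x$ such that on the whole circle $|\zeta-z|=x$
$$\log|F(r\zeta)|\leq-\epsilon T+CT\tau\log(1/\tau)\leq-\epsilon T/2,$$
provided that $\epsilon_0$ is small enough.

By the argument principle, the number of zeros of $f(r\zeta)$ inside this circle is at most $xre^{-\epsilon T/2}$. This is less than $1$ for large $r$, because $F$ is transcendental and thus $T(r,F)/\log r\to\infty$. So there are no such zeros, and the lemma is proved.
\vspace{.1in}

{\em Proof of b).} We use the following theorem of Anderson and Eiderman \cite{AE}. For any points $t_1,\ldots,t_p$, $p\geq 2$, and any $P>0$, the set where $|\sum_l 1/(z-t_l)|>P$ can be covered by discs with the sum of radii at most $Cp\sqrt{\log p}/P$.

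It is enough to consider $\rho$ less than a small absolute constant, since $\delta(0,F)\leq 1$. We may also assume that $\delta(0,F)>0$, and decrease $\epsilon_0$ when necessary. Take $\epsilon$ as in Lemma~\ref{lemma4}, a large $r$ from Lemma~\ref{lemma3}, and put $\tau=\epsilon^2$. The set $E$ is at distance at least $\tau$ from the support of $\nu_r$. By (\ref{field}),
$$\left|\int\frac{d\nu_r(t)}{z-t}\right|\geq\frac{1}{10},\quad z\in E.$$

We modify $\nu_r$ in two steps. First we move each atom to a nearest point of the square lattice with mesh $\tau^2$. On $E$ this changes the integral by at most $C\rho$. At most $C\tau^{-4}$ lattice points are involved. Then we round the mass of each of them down to a multiple of $\tau^6$, which changes the integral by at most $C\tau$. In this way we obtain points $t_1,\ldots,t_p$, not necessarily distinct, with $p\leq C\rho\tau^{-6}\leq\tau^{-6}$ and
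$$\tau^6\left|\sum_{l=1}^p\frac{1}{z-t_l}\right|>\frac{1}{20},\quad z\in E.$$
Here $p\geq 2$, because a single term contributes at most $2\tau^5$. So $E$ can be covered by discs with the sum of radii at most $C\rho\sqrt{\log(1/\tau)}$. This sum is at least $1/4$, as $\{|z|:z\in E\}$ has length at least $1/2$. Hence
$$\epsilon\leq\exp(-c/\rho^2).$$
For small $\rho$ this excludes $\epsilon=\epsilon_0$, so $\delta(0,F)\leq\epsilon_0$. Letting $\epsilon\to\delta(0,F)$, we obtain b), and the theorem is proved.
\vspace{.1in}

Let us compare this with the earlier estimate $1-\cos\pi\rho$, which is of size $\rho^2$. Part b) replaces it by a bound which decreases faster than any power of $\rho$. Part a) shows that this bound cannot be improved, except for the values of the constants. We do not know whether $\rho^2\log d(\rho)$ has a limit as $\rho\to 0$.

The following heuristic remark, which is not used in the proofs, explains the number $1/2$ in the conjecture. The function
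$$\Re\sqrt{w^2-l^2}+l\log\left|w+\sqrt{w^2-l^2}\right|$$
is subharmonic, constant on $[-l,l]$, and asymptotic to $\Re w$ up to a logarithmic term. Its Riesz mass is $l$, one half of the length of the segment. Cancelling the field along radial segments therefore requires $dn/n=(1/2)\,d\log r$, which means order $1/2$. By (\ref{proj}) and (\ref{cap}), a Cantor set meets as many circles as a segment does, while it requires arbitrarily little charge. Cantor sets with a large projection were used by Anderson and Eiderman \cite{AE} to show that their theorem is sharp. There the field has to be large, while here it has to vanish, and this is what Lemma~\ref{lemma1} provides.

\end{document}
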